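\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\hG}{\widehat{\Gamma}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
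\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title[McKay correspondence in every characteristic]{A McKay correspondence for rational double points in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the McKay correspondence to all rational double points in positive characteristic, including those in characteristic $2$, $3$, and $5$ that are not linearly reductive quotients.

To each of them we attach a canonical sequence of finite group schemes. Their simple representations, taken together, correspond to the vertices of the affine Dynkin diagram, and a generalisation of McKay's formula gives the edges. For type $E_8$ in characteristic $5$, and only there, one of the group schemes must be taken in the Verlinde category. For a Klein singularity, the sequence has one term and we recover Liedtke's correspondence.

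We compute the resulting partition of the diagram in all cases, and we show that the representation ring with its Frobenius operator determines the singularity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The linearly reductive correspondence}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $X=\Spec R$ be a complete rational double point over $k$. Let $\Gamma$ be the dual graph of its minimal resolution and let $\hG$ be the associated affine Dynkin diagram. We write $I$ for the set of vertices of $\hG$, $0\in I$ for the extra vertex, and $C$ for the Cartan matrix. We let $(\delta_i)_{i\in I}$ be the vector in the kernel of $C$ with $\delta_0=1$.

Liedtke \cite[Theorems 1.1 and 1.4]{Li} carried McKay's correspondence \cite{McKay} over to \emph{Klein singularities}, which are the quotients of the plane by finite and linearly reductive subgroup schemes $G\subset\SL_{2,k}$. The simple representations of $G$ are indexed by $I$, and
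\begin{equation}\label{eq: classical}
 C\,=\,2-A,
\end{equation}
where $A$ is the matrix of tensoring with the tautological representation. This covers all rational double points if $p\geq7$. It leaves out $E_8$ if $p=5$, all $E_n$ if $p=3$, and all $D_n$ and $E_n$ if $p=2$. These are the cases where $p$ divides some $\delta_i$.

\subsection{Small characteristics}
In the missing cases, Artin \cite{Artin} found several singularities $D_n^r$ and $E_n^r$ for each diagram. Some of them are not quotient singularities by any finite group scheme \cite{LMM}. The recent correspondence of Satriano and Usatine \cite{SU} holds in all dimensions, but again concerns linearly reductive quotients.

The module-theoretic half of the correspondence is known in every characteristic. By Artin and Verdier \cite{AV}, the indecomposable reflexive $R$-modules $M_i$ are indexed by $I$. By Auslander and Reiten \cite{AR}, their almost split sequences give the edges of $\hG$. Takashima \cite{Ta} recently wrote down their matrix factorisations. McKay's tensor rule for these modules was studied in \cite{Au,GSV}, and it fails at the vertices with $p\mid\delta_i$. We supply the other half: groups whose simple representations account for all vertices, and a substitute for \eqref{eq: classical}.

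\subsection{McKay correspondence for all rational double points}
Let $\calC$ be the category of finitely generated reflexive $R$-modules with the reflexive tensor product. Let $K$ be its split Grothendieck ring, which has the basis $\{M_i\}_{i\in I}$. For a finite tensor category $\calT$, we write $\Gr(\calT)$ for its Grothendieck ring.

\begin{Theorem}\label{thm: main}
Let $X$ be a rational double point over $k$, with $p>0$ arbitrary. There are canonically associated finite symmetric tensor categories $\calT_0,\dots,\calT_\ell$, symmetric monoidal functors $\Phi_a:\calC\to\calT_a$, and self-dual objects $V_a\in\calT_a$ with the following properties.
\begin{enumerate}
\item \emph{(Group schemes)} We have $\calT_a\simeq\Rep(G_a)$ for a finite group scheme $G_a$ over $k$. If $p=3$, the symmetry may be twisted by a central element of order $2$. The only exception is $\calT_0$ for type $E_8$ and $p=5$, which is the product $\Ver_5\boxtimes\Ver_5^+$ of Verlinde categories.
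\item \emph{(Vertices)} For each $i\in I$, there is exactly one $a$ such that $P_i:=\Phi_a(M_i)$ is non-zero and projective. It has a unique simple quotient $L_i$. The map $i\mapsto L_i$ is a bijection
$$
 \{\mbox{vertices of }\hG\}\,\to\,\bigsqcup_{a=0}^{\ell}\,\{\mbox{simple objects of }\calT_a\}/\cong.
$$
\item \emph{(Edges)} For $L_i,L_j\in\calT_a$ and $l\in I$, consider the composition multiplicities
$$
 (A_a)_{ij}=[V_a\otimes L_j:L_i],\quad (B_a)_{ij}=[P_i:L_j],\quad D_{il}=[\Phi_a(M_l):L_i].
$$
Then $D$ is invertible over $\QQ$ and
\begin{equation}\label{eq: mckay}
 D\,C\,D^t\,=\,\bigoplus_{a=0}^{\ell}\,(2-A_a)\,B_a.
\end{equation}
\item \emph{(Conjugacy classes)} The $\Phi_a$ induce an isomorphism $K_\QQ\cong\prod_a\Gr(\calT_a)_\QQ$, and $\Spec K_\CC$ consists of $|I|$ reduced points.
\item \emph{(Klein singularities)} We have $\ell=0$ if and only if $X$ is a Klein singularity. Then $G_0\subset\SL_{2,k}$ is its linearly reductive group scheme, $V_0$ is the tautological representation, and \eqref{eq: mckay} is \eqref{eq: classical}.
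\end{enumerate}
\end{Theorem}

Thus, in every characteristic, the exceptional curves correspond to the simple objects of the $\calT_a$ other than the unit of $\calT_0$, and \eqref{eq: mckay} computes their intersection numbers. In \cite{Li}, conjugacy classes are defined as the points of the spectrum of the complexified Grothendieck ring. By (4), there are as many of them as vertices. We obtain only this equality of numbers and do not construct a canonical bijection of Ito--Reid type.

\begin{Remark}
Semi-simplicity has to be given up. Suppose that an object of categorical dimension $2$ in a semi-simple symmetric tensor category has McKay graph $\hG$. The simple objects on the arm starting at $0$ then have categorical dimensions $1,2,3,\dots$, and these must be non-zero in $k$. This fails in each of the missing cases.
\end{Remark}

\subsection{Cells and Artin's classification}
Theorem \ref{thm: main} partitions $I$ into \emph{cells} $c_a:=\{i: L_i\in\calT_a\}$. We compute them for every rational double point. Unlike $\hG$, they depend on Artin's coindex $r$. This leads to the following counterpart of the classification by McKay graphs in \cite[Theorem 1.1]{Li}.

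\begin{Theorem}[Theorem \ref{thm: cells}]
A rational double point over $k$ is determined up to isomorphism by the ring $K$, its basis $\{M_i\}$, and the Frobenius pull-back $F^*:K\to K$.
\end{Theorem}

\subsection{Origin of the methods}
The passage from a cell to a tensor category is a known device, see \cite{KMMZ}, \cite{St}, and \cite{CEO2}. We derive it from \cite{BEO} by a Perron--Frobenius argument in the spirit of \cite{KMMZ}. Fibre functors come from \cite{EO,CEO}. Our use of almost split sequences in $K$ is modelled on Benson and Parker \cite{BP}. Statement (2) resembles Brou\'e's parametrisation of $p$-permutation modules \cite{Broue}. The input particular to rational double points is Proposition \ref{prop: leading}, from which we deduce both the existence of the group schemes and \eqref{eq: mckay}.

\subsection{Organisation of this article}
\begin{itemize}
\item[-] Section \ref{sec: ideals} shows that the tensor ideals of $\calC$ form a chain.
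\item[-] Section \ref{sec: groups} constructs the $\calT_a$ and the $G_a$.
\item[-] Section \ref{sec: formula} proves \eqref{eq: mckay} and completes the proof of Theorem \ref{thm: main}.
\item[-] Section \ref{sec: cells} determines the cells.
\end{itemize}

\section{Reflexive modules and tensor ideals}\label{sec: ideals}

In this section, we use the shape of $\hG$ to control tensor products. We identify $\calC$ with the category of vector bundles on $U:=X\setminus\{\mm\}$. It is rigid, symmetric, and Krull--Schmidt. We denote a module and its class in $K$ by the same letter. In $\calC$, the symbol $[W:M_i]$ is the multiplicity of $M_i$ as a direct summand of $W$.

\subsection{Almost split sequences}
We recall the following from \cite{AV,Au,AR}, see also \cite[Section 2]{Ta}. We have $M_0=R$, and $M_i$ has rank $\delta_i$. For $i\neq0$, the first Chern class of the vector bundle that $M_i$ defines on the minimal resolution is dual to the $i$th exceptional curve. For each $i\in I$, there is a complex
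$$
 \sigma_i\,:\quad 0\,\to\,M_i\,\to\,\bigoplus_{\text{edges }i-j}M_j\,\to\,M_i
$$
such that $\Hom(W,\sigma_i)$ is a resolution of $\Hom(W,M_i)/\rad(W,M_i)$ for all $W\in\calC$. It restricts to a short exact sequence on $U$, and its dual is the complex belonging to $M_i^\vee$. For $i\neq0$ it is the almost split sequence, and $\sigma_0$ is the fundamental sequence. We set
$$
 s_i\,:=\,\sum_j C_{ij}M_j\,\in\,K.
$$
Tensoring with a line bundle permutes the $\sigma_i$. Hence the class group acts on $\hG$, transitively on the vertices of rank $1$.

The \emph{defect} at $j$ of an exact sequence $0\to W'\to W\to W''\to0$ of vector bundles on $U$ is the dimension $\partial_j$ of the cokernel of $\Hom(M_j,W)\to\Hom(M_j,W'')$. It is finite, since the sequence splits locally on $U$.

\begin{Lemma}\label{lem: defect}
We have $W'+W''-W=\sum_j\partial_js_j$. In particular, for all $W\in\calC$ and $i\in I$,
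\begin{equation}\label{eq: adjoint}
 W\cdot s_i\,=\,\sum_j\,[M_j\otimes W^\vee:M_i]\,s_j.
\end{equation}
\end{Lemma}

\begin{proof}
Set $M:=\bigoplus M_j$. Applying $\Hom(M,-)$ to the sequence gives a projective resolution of an $\End(M)$-module in which the $j$th simple module occurs $\partial_j$ times. That simple module is resolved by $\Hom(M,\sigma_j)$. Comparing Euler characteristics gives the first claim. Applying it to $W\otimes\sigma_i$ gives \eqref{eq: adjoint}.
\end{proof}

\subsection{Ideals}
An \emph{ideal} is a non-empty subset $J\subseteq I$ such that all indecomposable summands of $W\otimes M_j$ belong to $J$ whenever $j\in J$ and $W\in\calC$. Ideals are stable under the class group. They are also stable under duality, because $M^\vee$ is a summand of $M^\vee\otimes M\otimes M^\vee$.

\begin{Lemma}\label{lem: negligible}
A vertex $i$ generates the ideal $I$ if and only if $p\nmid\delta_i$.
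\end{Lemma}

\begin{proof}
If $p\nmid\delta_i$, then the trace splits $R$ off $M_i\otimes M_i^\vee$. Conversely, if $R$ is a summand of $M_i\otimes W$, then some endomorphism $\lambda+g$ of $M_i$, with $\lambda\in k$ and $g$ in the radical, has invertible trace. We have $\tr(g)^{p^e}=\tr(g^{p^e})\in\mm$ for large $e$. Thus $\lambda\delta_i\neq0$ in $k$.
\end{proof}

\begin{Proposition}\label{prop: leading}
Every ideal $J$ contains a vertex $d$ that lies on all paths from $0$ to $J$. The module $M_d$ is self-dual, and
$$
 M_d\cdot M_j=\delta_d\,M_j\quad\mbox{for }j\in J,\qquad\quad M_d\cdot s_i=0\quad\mbox{for }i\notin J.
$$
The ideals are totally ordered by inclusion.
\end{Proposition}

\begin{proof}
For $J=I$, take $d=0$. Otherwise, all ranks in $J$ are divisible by $p$, so the type is $D$ or $E$. In types $D_n$ and $E_8$, the vertices with $p\mid\delta_i$ lie on a single path starting at $0$. In types $E_6$ and $E_7$, stability under the class group shows that $J$ meets the path from $0$ to the branch vertex, unless $J$ consists of the vertex on the short arm of $\widehat{E}_7$. In each case, the vertex $d$ of $J$ nearest to $0$ lies on all paths from $0$ to $J$.

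Let $\QQ J$ be the span of $\{M_j\}_{j\in J}$ and let $\Sigma$ be the span of $\{s_i\}_{i\notin J}$. Both are ideals of $K_\QQ$, the latter by \eqref{eq: adjoint}. Proper principal submatrices of $C$ are invertible, so $K_\QQ=\QQ J\oplus\Sigma$. Hence $\QQ J\cdot\Sigma=0$.

Let $I_0$ be the connected component of $\hG\setminus J$ containing $0$. Its only neighbour in $J$ is $d$. Thus $M_d$ and $\{s_i\}_{i\in I_0}$ span the same space as $M_d$ and $\{M_i\}_{i\in I_0}$. In particular, $1\in\lambda M_d+\Sigma$ for some $\lambda\in\QQ$, and taking ranks gives $\lambda=1/\delta_d$. Therefore $M_d/\delta_d$ is the unit of the ring $\QQ J$. This proves the formulas and the self-duality.

In particular, $d$ generates $J$. The union of two ideals is an ideal, so it is generated by one vertex and equals one of the two.
\end{proof}

\begin{Definition}
Let $I=J_0\supsetneq\dots\supsetneq J_\ell$ be the ideals and set $J_{\ell+1}:=\emptyset$. The \emph{cells} are the sets $c_a:=J_a\setminus J_{a+1}$. The vertex $d_a\in c_a$ given by Proposition \ref{prop: leading} is called \emph{leading}.
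\end{Definition}

Each vertex of $c_a$ generates $J_a$, and $c_0=\{i:p\nmid\delta_i\}$.

\section{The group schemes of a rational double point}\label{sec: groups}

In this section, we attach a tensor category to each cell and find a fibre functor on it. We fix $a$ and write $c=c_a$, $d=d_a$, and $q=\delta_d$. In a finite tensor category, $\dim$ denotes the Frobenius--Perron dimension.

\subsection{The tensor category of a cell}
The element $\sum_{i\in I}M_i$ acts on $\RR J_a/\RR J_{a+1}$ by a strictly positive matrix. Its Perron--Frobenius eigenvector $Q=\sum_{i\in c}w_iM_i$, with all $w_i>0$, is unique up to scaling. It is therefore an eigenvector for all of $K$. We obtain a ring homomorphism $|\cdot|:K\to\RR$ with
$$
 W\cdot Q\,\equiv\,|W|\,Q \pmod{\RR J_{a+1}}.
$$
It is non-negative on modules, it vanishes on $J_{a+1}$, and $|M_d|=q$. It is positive at all other vertices, since each of them generates an ideal containing $d$.

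Every morphism $f$ of $\calC$ is the direct sum of an isomorphism $f'$ and a radical morphism. The source $W$ of $f'$ is unique up to isomorphism. We set
$$
 \mu(f):=|W|,\qquad \nu(f):=|Q|^{-1}\sum_{i\in c}w_i\,\mu(f\otimes M_i).
$$
Both functions are additive on direct sums, and they agree on isomorphisms. Since $\mu(f\otimes Z)\geq|Z|\,\mu(f)$ for all $Z\in\calC$, we have $\nu\geq\mu$. The eigenvector property gives $\nu(f\otimes Z)=|Z|\,\nu(f)$.

We have $\nu(f)=0$ if and only if no $f\otimes M_i$ with $i\in c$ has an invertible component between summands from $c$. Hence these $f$ form a tensor ideal $\calI$ of morphisms. It contains $\mm\Hom(-,-)$. Thus $\calC/\calI$ is a Krull--Schmidt category with finite-dimensional $\Hom$-spaces, in which $M_i=0$ if and only if $i\in J_{a+1}$.

An object $Z$ is called \emph{splitting} if every morphism of the form $f\otimes Z$ is the direct sum of an isomorphism and a zero morphism.

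\begin{Lemma}\label{lem: splitting}
The indecomposable splitting objects of $\calC/\calI$ are the $M_i$ with $i\in c$, and tensoring with any of them is faithful.
\end{Lemma}

\begin{proof}
Faithfulness follows from $\nu(f\otimes M_i)=|M_i|\,\nu(f)$. Next,
$$
 \sum_{i\in c}w_i\,\nu(f\otimes M_i)\,=\,|Q|\,\nu(f)\,=\,\sum_{i\in c}w_i\,\mu(f\otimes M_i).
$$
Since $\nu\geq\mu$, we get $\nu(f\otimes M_i)=\mu(f\otimes M_i)$ for all $i\in c$. So the radical part of $f\otimes M_i$ lies in $\calI$, and $M_i$ is splitting. Conversely, let $Z$ be indecomposable and splitting. The evaluation map $Z\otimes M_d^\vee\otimes M_d\to Z$ is non-zero and split, so $Z$ belongs to $J_a$.
\end{proof}

We use \cite[Theorem 1.2]{BEO} in the following form. Let $\mathcal D$ be a $k$-linear Karoubian rigid monoidal category with finite-dimensional $\Hom$-spaces. Assume that it has finitely many indecomposable splitting objects and that tensoring with their sum is faithful. Then there is a faithful monoidal functor from $\mathcal D$ to a finite multitensor category that identifies the splitting objects with the projective objects. The target is the category of modules over the endomorphism algebra of that sum. Its tensor product extends the one on projectives, so it inherits a symmetry from $\mathcal D$.

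For $\mathcal D=\calC/\calI$, this yields
$$
 \Phi=\Phi_a\,:\,\calC\,\to\,\calT=\calT_a.
$$
A symmetric multitensor category is a product of tensor categories. Tensor products of non-zero projectives of $\calT$ are non-zero, so $\calT$ is a tensor category. For $i\in c$, we set $P_i:=\Phi(M_i)$ and let $L_i$ be its simple quotient. These are all simple objects of $\calT$. The eigenvector property gives $\dim\Phi(W)=|W|$.

\begin{Lemma}\label{lem: basic}
Let $j\in c$, $W\in\calC$, and $Z\in\calT$.
\begin{enumerate}
\item All morphisms $P_j\to\Phi(W)$ and $\Phi(W)\to P_j$ come from $\calC$. If $i\notin c$, then $\Phi(M_i)$ has no non-zero projective summand.
\item We have $P_d\cdot Z=qZ$ in $\Gr(\calT)$. In particular, $P_d$ has $q$ composition factors, all equal to $L_d=\one$.
\item We have $[M_j\otimes W^\vee:M_d]=[\Phi(W):L_j]$. In particular, $M_d$ is a summand of $M_j\otimes M_j^\vee$.
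\end{enumerate}
\end{Lemma}

\begin{proof}
A morphism $P_j\to\Phi(W)$ lifts along the epimorphism $\Phi(W\otimes M_d^\vee\otimes M_d)\to\Phi(W)$, and $\Phi$ is full on splitting objects. Duality gives the other direction. If $P_j$ is a summand of $\Phi(M_i)$, we thus find morphisms $M_j\to M_i\to M_j$ with invertible composite, so $i=j$. This proves (1).

Claim (2) follows from
$$
 \Hom(P_j,P_d\otimes Z)\,=\,\Hom(P_d^\vee\otimes P_j,Z)\,=\,\Hom(P_j,Z)^{\oplus q}.
$$
In (3), both sides are the dimension of $\Hom(P_j\otimes\Phi(W)^\vee,\one)=\Hom(P_j,\Phi(W))$.
\end{proof}

For $a=0$, the unit is projective, so $\calT_0$ is semi-simple.

\subsection{Quotient singularities}
If $X$ is a quotient singularity, then the last cell recovers the group scheme.

\begin{Proposition}\label{prop: quotient}
Let a finite group scheme $G$ act on $S=k[[u,v]]$, fixing the closed point scheme-theoretically and freely elsewhere, with $S^G=R$. Then $\calT_\ell\simeq\Rep(G)$, and $c_\ell$ consists of the modules $(S\otimes P)^G$, where $P$ runs through the indecomposable projective representations. If $G$ is linearly reductive, then $\ell=0$.
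\end{Proposition}

\begin{proof}
By descent over $U$, the category $\calC$ is equivalent to the category of $G$-equivariant finite free $S$-modules. The fibre at the closed point defines a symmetric monoidal functor $\Psi:\calC\to\Rep(G)$.

The projective equivariant modules are the $S\otimes P$ with $P$ projective. On them, $\Psi$ is full and, by Nakayama's lemma, detects isomorphisms. They form an ideal. It is the smallest one, because every indecomposable projective representation is a summand of $P\otimes Z$ for a suitable $Z$ as soon as $P\neq0$.

For $i\in c_\ell$ and any morphism $f$, the morphism $\Psi(f)\otimes\Psi(M_i)$ is split. So it vanishes if and only if $f\otimes M_i$ is radical, and the kernel of $\Psi$ is $\calI$. Therefore $\Psi$ identifies the projectives of $\calT_\ell$ with those of $\Rep(G)$, compatibly with tensor products. This extends to the claimed equivalence. If $G$ is linearly reductive, then all equivariant free modules are projective.
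\end{proof}

\begin{Remark}
If $G$ is unipotent, then its length is one of the $\delta_i$. In \cite{LMM}, the singularity $E_8^1$ in characteristic $3$ is presented as a quotient by a unipotent group scheme of length $9$. Such an action therefore cannot fix the closed point scheme-theoretically. We apply the proposition only to constant and to linearly reductive group schemes.
\end{Remark}

\subsection{Fibre functors}
The Verlinde category $\Ver_p$ is the semi-simplification of $\Rep(\ZZ/p\ZZ)$. It is the category of vector spaces for $p=2$ and of super vector spaces for $p=3$. We use the following theorem, see \cite{EO} and \cite[Theorem 1.1 and Section 3.3]{CEO}. A finite symmetric tensor category has an exact symmetric tensor functor to $\Ver_p$, unique up to isomorphism, provided that $v^p:\one\to\Sym^pZ$ is non-zero for every non-zero $v:\one\to Z$.

\begin{Theorem}\label{thm: groups}
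Each $\calT_a$ has a fibre functor to $\Ver_p$. Unless $(p,\Gamma,a)=(5,E_8,0)$, we have $\calT_a\simeq\Rep(G_a)$ as in Theorem \ref{thm: main}(1). The kernel $H_a$ of the action of $G_a$ on $P_d$ is linearly reductive, and $G_a/H_a$ is unipotent of length $\delta_d$.
\end{Theorem}

\begin{proof}
Let $\tau_1,\dots,\tau_{p-1}$ be the adjacent transpositions and consider
$$
 f=\sum_i(1-\tau_i)\,:\,(M_d^{\otimes p})^{\oplus(p-1)}\,\to\,M_d^{\otimes p}.
$$
Its generic rank is $q^p-e$ with $e:=\binom{q+p-1}{p}$. By Proposition \ref{prop: leading}, the invertible part of $f\otimes M_d$ has source $M_d^{\oplus t}$ for some $t$. Comparing ranks gives $t\leq q^p-e$. The functor $\Phi$ kills the radical part of $f\otimes M_d$, so the image of $\Phi(f)$ has dimension $t$. Hence its cokernel $\Sym^pP_d$ has dimension at least $e$.

A composition series of $P_d$ induces a filtration of $\Sym^pP_d$. By Lemma \ref{lem: basic}(2), the associated graded object is a quotient of $\Sym^p(\one^{\oplus q})=\one^{\oplus e}$, so it equals the latter. Looking at the lowest step, we find $u^p\neq0$ for the inclusion $u:\one\to P_d$. Since $P_d$ is injective, $u$ factors through every non-zero $v:\one\to Z$. Thus $v^p\neq0$, and the fibre functor exists.

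If $p=2$, then Tannakian duality gives $G_a$. Let $p\geq5$. If $\ell=0$, then $X$ is a Klein singularity by \cite{Artin,Li}, and Proposition \ref{prop: quotient} applies. Otherwise $p=5$, the type is $E_8$, and $J_1$ is the vertex of rank $5$. Then $\one$ is the only simple object of $\calT_1$, so its fibre functor takes values in vector spaces. If $p=3$, we obtain a finite supergroup scheme $G_a$ with a parity element.

In all these cases, the restriction of $P_d$ to $H_a$ is both projective and trivial, so $H_a$ is linearly reductive. The quotient $G_a/H_a$ acts faithfully on $P_d$, whose composition factors are trivial. It is thus an ordinary unipotent group scheme, and $P_d$ is its regular representation. Finally, linearly reductive supergroup schemes in odd characteristic are purely even \cite{Ma}. Hence for $p=3$ the supergroup scheme $G_a$ is purely even and its parity element is central.
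\end{proof}

\section{McKay's formula}\label{sec: formula}

In this section, we express $C$ through the categories $\calT_a$ and finish the proof of Theorem \ref{thm: main}.

\subsection{The tautological objects}
We define $V_a$ to be the middle cohomology of the complex $\Phi_a(\sigma_{d_a})$. It is self-dual because $\sigma_{d_a}$ is.

\begin{Proposition}\label{prop: rule}
In $\Gr(\calT_a)$, we have
$$
 \Phi_a(s_j)=0\quad\mbox{for }j\notin J_a,\qquad\quad \Phi_a(s_j)=(2-V_a)\,L_j\quad\mbox{for }j\in c_a.
$$
\end{Proposition}

\begin{proof}
The first formula follows from $M_d\cdot s_j=0$ and Lemma \ref{lem: basic}(2).

By Lemma \ref{lem: basic}(1) and the defining property of $\sigma_d$, the last map of $\Phi(\sigma_d)$ has image $\rad P_d$, hence cokernel $\one$. By duality, the first map has kernel $\one$. Thus $\Phi(s_d)=2-V_a$.

Now apply $\Phi$ to \eqref{eq: adjoint} with $i=d$. The terms with $j\notin J_a$ vanish, and those with $j\in J_{a+1}$ have coefficient zero. Lemma \ref{lem: basic}(3) gives
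$$
 \Phi(W)\cdot(2-V_a)\,=\,\sum_{j\in c_a}\,[\Phi(W):L_j]\,\Phi(s_j).
$$
By Lemma \ref{lem: basic}(2), we can choose $W$ such that $\Phi(W)=P_d\otimes L_j$ has class $qL_j$. The claim follows.
\end{proof}

\begin{Theorem}\label{thm: formula}
The matrix $D$ is invertible over $\QQ$, and \eqref{eq: mckay} holds. Moreover, $\dim V_\ell=2$, and $\dim V_a<2$ for $a<\ell$.
\end{Theorem}

\begin{proof}
Since $\Phi_a$ kills $J_{a+1}$, the matrix $D$ is block triangular with diagonal blocks $B_a^t$. These are invertible, because each $qL_j$ is the class of a projective. For $i\in c_a$ and $l\in c_b$, we have
$$
 (DCD^t)_{il}\,=\,\sum_j\,[\Phi_a(s_j):L_i]\,[\Phi_b(M_j):L_l].
$$
Only $j\in J_a\setminus J_{b+1}$ contribute. So this entry vanishes for $b<a$ and, by symmetry of the matrix, for $b>a$. For $b=a$, Proposition \ref{prop: rule} gives the entry of $(2-A_a)B_a$.

Set $x_j:=\dim\Phi_a(M_j)$. Evaluating \eqref{eq: mckay} on the vector $(\dim L_i)_{i\in c_a}$ gives
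$$
 x^tCx\,=\,(2-\dim V_a)\sum_{i\in c_a}\dim L_i\cdot\dim P_i.
$$
The left side is non-negative and vanishes only if $x$ is a multiple of $\delta$. For $a<\ell$, we have $x_0=1$ and $x$ has a zero entry. For $a=\ell$, taking ranks in $W\cdot Q=|W|\,Q$ shows $x=\delta$.
\end{proof}

\begin{Example}
For type $D_4$ and $p=2$, the cell $c_0$ consists of the four leaves and $c_1$ of the centre. We have $G_0=\boldsymbol{\mu}_2\times\boldsymbol{\mu}_2$ and $V_0=0$, while $G_1$ has length $2$. The rows of $D$ are the unit vectors of the leaves and $\delta$. Formula \eqref{eq: mckay} reads $DCD^t=\mathrm{diag}(2,2,2,2,0)$.
\end{Example}

From now on, we name the non-zero vertices in type $E$ by their ranks, with $2$ the neighbour of $0$:
$$
\begin{array}{lll}
 \widehat{E}_7: & 0-2-3-4-\bar3-\bar2-\bar1, & \mbox{with $2'$ joined to $4$},\\
 \widehat{E}_8: & 0-2-3-4-5-6-4'-2', & \mbox{with $3'$ joined to $6$}.
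\end{array}
$$
We write $N:=M_{2'}$. In type $E_8$ with $p$ odd, we have $N\otimes N=R\oplus\Sym^2N$. By Lemma \ref{lem: basic}(3) for $a=0$, the module $\Sym^2N$ has no summand of rank $1$. So it is $M_3$ or $M_{3'}$.

\begin{Example}\label{ex: verlinde}
Let the type be $E_8$ and $p=5$. By Proposition \ref{prop: rule}, the McKay graph of $V_0$ is $\widehat{E}_8\setminus\{5\}=A_4\sqcup A_4$. Hence $\dim V_0=(1+\sqrt5)/2$, and $\calT_0$ is not the representation category of a group scheme over $k$.

The graph also shows that $\one,L_2,L_3,L_4$ obey the fusion rules of $\Ver_5$, that $L_3L_{2'}=L_6$, and that $L_4L_{2'}=L_{3'}$. The first equation excludes $L_3$ from $L_{2'}^2$. Thus $L_{3'}^2=L_{2'}^2=1+L_{3'}$. Comparing Frobenius--Perron and categorical dimensions, we see that the fibre functor identifies the subcategories spanned by $\one,L_2,L_3,L_4$ and by $\one,L_{3'}$ with $\Ver_5$ and its even part $\Ver_5^+$. The eight products of these objects are the simple objects of $\calT_0$. So $\calT_0\simeq\Ver_5\boxtimes\Ver_5^+$.
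\end{Example}

\subsection{Proof of Theorem \ref{thm: main}}
Claim (1) is Theorem \ref{thm: groups} together with Example \ref{ex: verlinde}. Claim (2) follows from the construction and Lemma \ref{lem: basic}(1). Claim (3) and the isomorphism in (4) follow from Theorem \ref{thm: formula}.

To finish (4), let $m_W$ be the matrix of multiplication by $W$ on $K$. Then \eqref{eq: adjoint} reads $m_WC=Cm_{W^\vee}^t$. The image $K^0\subset K_\RR$ of $C$ is the kernel of the rank. It carries the positive definite form $(Cu,Cv):=u^tCv$, for which $m_{W^\vee}$ is adjoint to $m_W$. So $K$ acts on $K^0$ by commuting normal operators. The eigenvector $Q$ of the last cell spans an invariant complement. Hence $K_\CC$ is semi-simple as a module over itself, that is, $K_\CC\cong\CC^{|I|}$.

For (5), we have $\ell=0$ if and only if $p$ divides no $\delta_i$. By \cite{Artin,Li}, this holds precisely for the Klein singularities. In this case, Proposition \ref{prop: quotient} identifies $G_0$ with the given group scheme. The complex $\sigma_0$ corresponds to the Koszul complex of the closed point of $\Spec S$, whose differentials vanish on the fibre. Thus $V_0$ is the tautological representation. Finally, $D$ and $B_0$ are identity matrices. \qed

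\section{The cells in small characteristics}\label{sec: cells}

In this section, we go through the singularities with $\ell>0$, using the equations and the numbering of \cite{Artin}. In type $D_n$, we number the vertices of rank $2$ by $1,\dots,n-3$, starting next to $0$. For $D_n^r$ with $p=2$, we set
$$
 m:=\lfloor n/2\rfloor,\qquad t:=2(m-r)-1,\qquad b:=\min\{t,m-1\},\qquad M_{-1}:=R^2.
$$

\begin{Theorem}\label{thm: cells}
The cells $c_1,\dots,c_\ell$ and some Frobenius pull-backs are as follows.
{\small
$$
\begin{array}{c|l|l|l}
p&X&c_1,\dots,c_\ell&\mbox{Frobenius}\\ \hline
5&E_8^0,E_8^1&\{5\}&F^*M_2=R^2,\ M_2\\ \hline
3&E_6^0,E_6^1&\{3\}&F^*M_2=R^2,\ M_2\\
 &E_7^0,E_7^1&\{3,\bar3\}&F^*M_2=R^2,\ M_2\\
 &E_8^0,E_8^1&\{3,6\},\{3'\}&F^*N=R^2,\ M_2\\
 &E_8^2&\{3,6,3'\}&\\ \hline
2&D_n^r&\{j,n-2-j\}\mbox{ for }1\leq j<b,&F^*M_{m-1}=M_{2r-1}\\
 &&\quad\{b,\dots,n-2-b\}&\\
 &E_6^0,E_6^1&\{\mbox{vertices of rank }2\}&F^*M_2=R^2,\ M_2\\
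 &E_7^0,E_7^1&\{2,\bar2\},\{4\},\{2'\}&F^*N=R^2,\ M_2\\
 &E_7^2&\{2,\bar2\},\{4,2'\}&\\
 &E_7^3&\{2,\bar2,2'\},\{4\}&\\
 &E_8^0,E_8^1,E_8^2&\{2,6\},\{4\},\{4'\},\{2'\}&F^*N=R^2,\ M_2,\ N\\
 &E_8^3&\{2,6\},\{4,2'\},\{4'\}&\\
 &E_8^4&\{2,6,2'\},\{4,4'\}&
\end{array}
$$}
In particular, $X$ is determined by the ring $K$, its basis, and $F^*$.
\end{Theorem}

The last assertion follows from the table. The eigenvector $Q$ of the last cell shows that the rank is the only homomorphism $K\to\RR$ that is positive on the basis. The ranks determine $\Gamma$, the cells determine the row, and $F^*$ determines the singularity within its row. The rest of this section establishes the table.

\subsection{Extensions of rank two}
In each case, $R=k[[x,y,z]]/(f)$ is free over $k[[x,y]]$ on $1,z$. So $H^1(U,\OO)=R_{xy}/(R_x+R_y)$ has the basis $x^{-i}y^{-j}$, $zx^{-i}y^{-j}$ with $i,j\geq1$. We set $\xi_j:=z/(xy^j)$.

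Let $W(\xi)$ be the extension of $\OO$ by $\OO$ with class $\xi$. Then $F^*W(\xi)=W(F\xi)$. The class $\xi_1$ spans the socle, so $W(\xi_1)$ is the middle term of $\sigma_0$. For $W\in\calC$, let $\mathfrak e(W)$ be the ideal generated by the entries of a minimal presentation matrix.

\begin{Lemma}\label{lem: entries}
Let $\Ann(\xi)$ be generated by a regular sequence $a_1,a_2,a_3$ of $k[[x,y,z]]$ with $f=\sum a_ib_i$. If some $b_i$ is a unit, then $W(\xi)$ is free. Otherwise, it has no free summand and $\mathfrak e(W(\xi))=(a_1,a_2,a_3,b_1,b_2,b_3)$.
\end{Lemma}

\begin{proof}
The sequence $0\to R\to W(\xi)\to\Ann(\xi)\to0$ shows that $W(\xi)$ and $\Ann(\xi)$ have the same high syzygies. If some $b_i$ is a unit, then $\Ann(\xi)$ is a parameter ideal and these vanish. Otherwise, Tate's resolution \cite{Tate} of $R/\Ann(\xi)$ is minimal. It eventually consists of $4\times4$ matrices of rank $2$ with entries $0,\pm a_i,\pm b_i$. Over a hypersurface, the high even syzygies of $W(\xi)$ are $W(\xi)$ with its free summands removed, and the claim follows.
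\end{proof}

In type $E_8$, the only modules of rank $2$ are $R^2$, $M_2$, and $N$. We have $\mathfrak e(M_2)=\mm$, while $\Ann(\xi_2)=\mathfrak e(W(\xi_2))=(x,y^2,z)$. Thus $N=W(\xi_2)$.

\begin{Lemma}\label{lem: algebra}
Let $p=2$ and let $0\to\OO\to W\to\mathcal L\to0$ be an extension of line bundles with class $\xi\in H^1(U,\mathcal L^{-1})$. Assume that $W$ is indecomposable and $W\otimes\mathcal L\cong W$. If $F\xi\in H^0(U,\mathcal L^{-1})\cdot\xi$, then $W$ is leading. The converse holds if the defect of the extension vanishes at $W$.
\end{Lemma}

\begin{proof}
Note that $W$ is self-dual. Choose local bases $1,\tau_\alpha$ of $W$. Local algebra structures $\tau_\alpha^2=a\tau_\alpha+b_\alpha$ glue if and only if $a$ is a section of $\mathcal L^{-1}$ and $F\xi-a\xi$ is the coboundary of $(b_\alpha)$. So the condition on $F\xi$ says that $W$ is an algebra with the given section as unit. In that case, multiplication splits
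\begin{equation}\label{eq: square}
 0\,\to\,W\,\to\,W\otimes W\,\to\,\mathcal L\otimes W\,\to\,0.
\end{equation}
Then $W\otimes W^\vee\cong W^{\oplus2}$, and $W$ is leading by Lemma \ref{lem: basic}(3).

Conversely, let $W$ be leading. The defect of \eqref{eq: square} at $W$ is twice that of the given extension, so it is zero and \eqref{eq: square} splits. This gives a product on $W$ with left unit $1$. Right multiplication by $1$ fixes $1$, so it is not in the radical and is an automorphism. Composing the product with its inverse in the first variable makes $1$ a two-sided unit.
\end{proof}

\subsection{Odd characteristic and type $E_6$}
In the rows of the table that list $F^*M_2$, the set $J_1$ is one orbit of the class group and hence one cell. Expanding $F\xi_1=z^p/(x^py^p)$ gives zero for $r=0$ and a non-zero multiple of $\xi_1$ for $r=1$.

Now let $p=3$ and consider $E_8^r$. We have $2s_{2'}+s_{4'}=3N-M_6$, so Proposition \ref{prop: leading} gives $NM_3=M_6$. As $R$ is a summand of $N\otimes N$, it follows that $6\in c_1$. The singularity $E_8^2$ is a quotient by the binary tetrahedral group \cite{Artin}, which has three simple representations over $k$. So $c_1=J_1$ by Proposition \ref{prop: quotient}.

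For $r=0,1$, we have $f=z^2+x^3+y^5+rx^2y^3$ and
$$
 -F\xi_2\,=\,z/(x^3y)+rz/(xy^3).
$$
The annihilator is $(x^3,y,z)$ for $r=0$. For $r=1$ it is $(z,x^2-y^2,xy)$, and
$$
 f\,=\,z\cdot z+(x^2-y^2)(x-y^3)+xy\,(y+2xy^2).
$$
Lemma \ref{lem: entries} gives $F^*N=R^2$ and $F^*N=M_2$, respectively. Set $T:=\Sym^2N$. Since $Ts_0=0$, we have $T\cdot F^*N=2T$ in both cases.

Suppose that $T$ lies in $c_1$. Since $P_3\otimes\Phi_1(N)=P_6$ is indecomposable, $\Phi_1(N)=L_6$. The projective $\Phi_1(N\otimes T)$ maps non-trivially to $\Phi_1(N)$, so $NT=M_6$ by rank. Then $NM_6=N^2M_3=M_3+3T$, and hence $T(N^3-3N)=M_6$. On the other hand, the product of the Steinberg representation of $\SL_2$ with the Frobenius twist of the standard representation is tilting. Tilting modules are determined by their characters, so $T(N^3-3N)=T\cdot F^*N=2T$. This is a contradiction. Thus $T=M_{3'}$ and $c_2=\{3'\}$.

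\subsection{Type $D_n$ in characteristic $2$}
Here
$$
 f\,=\,z^2+x^2y+uy^m+\varepsilon xy^{m-r}z,
$$
where $u=x$ for $n$ even and $u=z$ for $n$ odd. We have $\varepsilon=0$ for $r=0$ and $\varepsilon=1$ otherwise. Set $h:=n-2$.

The line bundle $\mathcal L=(y,z)$ satisfies $\mathcal L^2=(y)$. It is a neighbour of $M_1$, because the strict transform of $y=z=0$ passes through an $A_1$-point of the blow-up of $\mm$. In particular, $M_j\otimes\mathcal L\cong M_j$ for $0<j<h$. We call the two line bundles other than $\OO$ and $\mathcal L$ \emph{far}. With $w^2=y$ and $v=z/w$, the $\boldsymbol{\mu}_2$-cover defined by $\mathcal L$ is
$$
 \widetilde R\,=\,R\oplus\mathcal L^{-1}w\,=\,k[[x,w,v]]/(v^2+x^2+u'w^h+\varepsilon xvw^t),\qquad u'\in\{x,v\}.
$$
For $0<j<h$, the class $\eta_j:=v/(xw^j)$ defines an extension $W_j$ of $\mathcal L^{j+1}$ by $\OO$.

We claim that $W_j=M_j$. The defects at $\OO$ and $\mathcal L$ add up to the length of $\widetilde R\eta_j$, which is $j$. The graded reflexive ideal $\mathfrak b=(x,v)\subset\widetilde R$ is not principal, so as an $R$-module it is the sum of the far line bundles. By the equation of $\widetilde R$, both $x\eta_j$ and $v\eta_j$ vanish in $H^1(U,\mathfrak b)$. So the defects at the far vertices are zero.

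Let $\theta$ be the linear form on $K$ with value $0$ on $\OO$ and $\mathcal L$, value $i$ on $M_i$ for $0<i<h$, and value $h/2$ on the far line bundles. Then $\theta(s_i)=0$ for $0<i<h$, and $\theta(s_i)=-1$ at $\OO$ and $\mathcal L$. Lemma \ref{lem: defect} gives $\theta(W_j)=j$. It also shows that both far line bundles occur in $W_j$ with the same multiplicity $\partial_{h-1}$. Since $W_j$ has rank $2$ and $0<j<h$, the claim follows.

For $j\leq m-1$, we compute $F\eta_j=\varepsilon\eta_{2j-t}$, where $\eta_i=0$ for $i\leq0$. This gives $F^*M_{m-1}=M_{2r-1}$. For $j\leq b$, it reads $F\eta_j=\varepsilon w^{t-j}\eta_j$, so the vertices $1,\dots,b$ are leading by Lemma \ref{lem: algebra}. The cells are stable under $j\mapsto h-j$. This settles the case $b=m-1$.

Let $b=t<m-1$, and set $s:=m-r$ and $\kappa:=h-2t$. Since $c_\ell\subseteq\{b,\dots,h-b\}$, it suffices to show $|c_\ell|\geq\kappa+1$. We use Artin's double cover. Let $\lambda,\lambda'$ be the roots of $\lambda^2+y^s\lambda+y$, and set
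$$
 \alpha:=(z+\lambda x)/y^s,\qquad \alpha':=(z+\lambda'x)/y^s.
$$
Then $x=\alpha+\alpha'$, $z=\lambda'\alpha+\lambda\alpha'$, and $\alpha\alpha'=uy^{m-2s}$. After translating $\alpha$ and $\alpha'$, the equation becomes $\alpha\alpha'=y^\kappa$ over $k[[\lambda]]$. This is an $A_{2\kappa-1}$-singularity, and the involution $\iota$ fixes only its closed point. We obtain an \'etale double cover $\pi:U'\to U$.

Every vector bundle on $U'$ is a sum of line bundles $\chi$. The ring $\End(\pi_*\chi)=\End(\chi)\oplus\Hom(\iota^*\chi,\chi)$ is local because $p=2$. By the projection formula, the $\pi_*\chi$ form an ideal and each of them generates it. So they form $c_\ell$. Their number is the number of orbits of $\iota$ on $\mathrm{Pic}(U')\cong\ZZ/2\kappa\ZZ$, which is at least $\kappa+1$.

\subsection{Types $E_7$ and $E_8$ in characteristic $2$}
Here $f=z^2+x^3+xy^3+zg$ with $g=0,x^2y,y^3,xy$ for $E_7^0,\dots,E_7^3$. For $E_8^0,\dots,E_8^4$, we have $f=z^2+x^3+y^5+zg$ with $g=0,xy^3,xy^2,y^3,xy$. Since $V_a=2-\Phi_a(s_{d_a})$ has categorical dimension $2=0$, its dimension is even. Thus $V_a=0$ for $a<\ell$ by Theorem \ref{thm: formula}. We use Proposition \ref{prop: rule} throughout.

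\emph{Step 1: the vertices other than $2'$.}
We have $d_1=2$. For $i\in c_1$, the projective $P_2\otimes L_i$ has class $2L_i$ and contains $P_i$ exactly $[L_i\otimes L_i^\vee:\one]$ times. So $P_i$ has class $L_i$ or $2L_i$. If $\dim L_i$ is even, then this multiplicity is at least $2$ and $P_i=L_i$.

The relations at $0,2,3$ give $\Phi_1(M_4)=2V_1$. If $4\in c_1$, then $L_4=V_1$ has even dimension and $P_4=2L_4$, which is impossible. Hence $d_2=4$ and $V_1=0$.

In type $E_8$, the equation $M_2s_{3'}=0$ gives $M_2M_{3'}=M_6$. Since $M_{3'}$ has odd rank, $6\in c_1$. The relations at $5,3',6$ give $2L_6=P_6-\Phi_1(M_{4'})$, which forces $4'\in J_2$. In $\Gr(\calT_2)$, the relations at $0,2,3,4,5,6,3'$ give
\begin{equation}\label{eq: second cell}
 \Phi_2(M_{4'})=2V_2,\qquad \Phi_2(M_6)=2+2V_2.
\end{equation}
So $4'\in c_2$ if $\ell=2$, and $d_3=4'$ otherwise.

The singularities $E_7^3$ and $E_8^4$ are quotients by $\ZZ/4\ZZ$ and $\ZZ/3\ZZ\rtimes\ZZ/4\ZZ$, respectively \cite{Artin}. Proposition \ref{prop: quotient} gives $c_\ell=\{4\}$ and $c_\ell=\{4,4'\}$, which settles these two cases.

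\emph{Step 2: when $2'$ is leading.}
In type $E_8$, set $\mathcal L:=\OO$ and $\xi:=\xi_2$. The extension with class $\xi$ is $N$, and $\partial_0=2$.

In type $E_7$, set $\mathcal L:=(x,z)$ and $\xi:=(z+g)/(x^2y)\in H^1(U,\mathcal L^{-1})$. Then $x\xi=\xi_1$ and $z\xi=0$ in $H^1(U,\OO)$. So the extension $W$ with class $\xi$ has image $\mathfrak b=(z,x^2,xy)$ in $\mathcal L$, and $\partial_0=1$. If $W$ were $R\oplus\mathcal L$, then $\mathfrak b=(s,ax,az)$ for some $s$ and some $a\in\mm$. This is impossible, because $az\in\mm\mathfrak b$ and $\mathfrak b$ needs three generators. Since $M_2$ and $M_{\bar2}$ have trivial determinant, $W=N$.

In the two types, we have respectively
$$
 2-N=2(s_0+s_2+\dots+s_6)+s_{4'}+s_{3'},\qquad 1+\mathcal L-N=\sum_{i\neq2'}s_i.
$$
Together with the values of $\partial_0$, Lemma \ref{lem: defect} gives $\partial_{2'}=0$. So Lemma \ref{lem: algebra} applies in both directions.

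In type $E_7$, we trivialise $\mathcal L^2$ by $x$ for $r\leq1$ and by $x+z$ for $r=2$. This identifies $H^0(U,\mathcal L^{-1})\xi$ with $k\xi_1$. Squaring $\xi$, we find
$$
\begin{array}{c|ccc|cccc}
X&E_7^0&E_7^1&E_7^2&E_8^0&E_8^1&E_8^2&E_8^3\\ \hline
F\xi&0&\xi_1&\xi_2&0&\xi_1&\xi_2&z/(x^2y)
\end{array}
$$
Among these, $2'$ is leading except for $E_7^2$ and $E_8^3$. With Step 1, this proves all rows but those two.

\emph{Step 3: the singularities $E_7^2$ and $E_8^3$.}
Here $F\xi_1=0$, so $F^*M_2$ is free. By Lemma \ref{lem: entries}, $F^*N$ has no free summand. In type $E_7$, it differs from $\mathcal L^{\oplus2}$, because $\mathfrak e(F^*N)=(x,y^2,z)$ and $\mathfrak e(\mathcal L)=(x,y^3,z)$. So $F^*N$ is indecomposable of rank $2$. If $2'\in c_1$, then $M_2$ is a summand of $N\otimes N^\vee$, and so $R$ is a summand of $F^*N\otimes F^*N^\vee$. This contradicts Lemma \ref{lem: negligible}. Hence $2'\in J_2$, which settles $E_7^2$.

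For $E_8^3$, suppose first that $2'\in c_3$. Then $N\otimes N=M_{4'}$ by Lemma \ref{lem: basic}(3). The defect of \eqref{eq: square} at $0$ is $\partial_{2'}=0$, so by Lemma \ref{lem: defect} its defect at $2'$ is $1$. Thus its class $\xi\cdot\mathrm{id}$ is non-zero and is killed by the radical of $\End(N)$. By local duality, this class is the map
$$
 \End(N)\to H^1(U,\OO),\qquad \varphi\mapsto\tr(\varphi)\,\xi.
$$
This map vanishes on the radical, and also on the identity since $p=2$. This is a contradiction, so $2'\in c_2$ and $N\otimes N=M_4$.

It remains to exclude $\ell=2$. In that case $V:=V_2$ and $L:=\Phi_2(N)$ have dimension $2$. The projective $L$ is simple, since projective covers of characters have dimension $4$. The relation at $2'$ and \eqref{eq: second cell} give $VL=2V$. So $V$ has no one-dimensional composition factor, and $V=L_{4'}$. The relation at $4'$ then gives $V^2=2+L$.

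The subgroup scheme $H_2$ of Theorem \ref{thm: groups} acts trivially on $L\otimes L^\vee=P_4$. So it acts on $L$ by a character $\chi$, and $\chi\neq1$ because $G_2/H_2$ is unipotent. Simple representations of the linearly reductive $H_2$ have odd dimension. Hence $VL=2V$ shows $V|_{H_2}=\psi\oplus\psi\chi$ for a character $\psi$. The stabiliser $G'$ of $\psi$ is open of index $2$ in $G_2$, and $V|_{G'}$ is a sum of characters. By $V^2=2+L$ and Clifford theory, so is the projective $L|_{G'}$. Thus $G'$ is linearly reductive and $\dim P_4\leq2$, a contradiction. This completes the proof of Theorem \ref{thm: cells}. \qed

\end{document}
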